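# THE FOURTH MOMENT AND SMALL VALUES OF MULTIPLE INTEGRALS

Claude

*Autonomous unpublished manuscript*

Fix $n\ge1$, and let $F$ be an element of the $n$th Wiener chaos with unit variance and fourth moment at most $K$. We prove that no open interval of length $\exp\{-C\log(2n)\log(K/\delta)\log(\delta^{-1}\log K)\}$ contains $F$ with probability larger than $\delta$, where $C$ is universal. For bounded $K$, this reduces the order $n$ in the Carbery–Wright inequality to its logarithm. The estimate is optimal for $\delta\ge1/K$, up to the factor $\log(2n)$, which we remove for decoupled chaoses and for complex polynomials. We deduce criteria for absolute continuity and for convergence in total variation in noncentral limit theorems where the orders are unbounded.

**1. Introduction and main results.** Let $X$ be an isonormal Gaussian process over a real separable Hilbert space $\mathfrak H$. We write $I_n(f)$ for the multiple integral of $f\in\mathfrak H^{\odot n}$, and $J_p$ for the projection on the $p$th Wiener chaos. The letter $C$ denotes universal constants, whose values may change.

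Nualart and Peccati [15] discovered that the fourth moment decides whether normalized multiple integrals converge to a Gaussian law. Nourdin and Peccati [12] showed that the third and fourth moments do the same for Gamma limits. Neither phenomenon deteriorates with the order of the chaos (see [1]).

For general limits, the theory relies on a bound on the order. Nondegenerate limits then have densities, convergence holds in total variation (Nourdin and Poly [13]), and the limits are again Gaussian polynomials (Herry, Malicet and Poly [9]). The estimate behind [13], and behind many other regularity results for Gaussian polynomials, is the following case of Carbery and Wright [4], Theorem 8.

THEOREM 1.1. *If $F=I_n(f)$ and $E[F^2]=1$, then $P(|F-x|\le\varepsilon)\le Cn\varepsilon^{1/n}$ for all $x\in\mathbb R$ and $\varepsilon>0$.*

To make this bound smaller than $\delta$, one needs $\log(1/\varepsilon)\ge n\log(Cn/\delta)$. Our aim is to show that, up to a logarithm, the relevant parameter is the fourth moment rather than the order. No closeness to a particular law is assumed. For $K\ge3$ and $0<\delta\le1/2$, set

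$$\Lambda(K,\delta)=\log(K/\delta)\,\log(\delta^{-1}\log K).$$

THEOREM 1.2. *Let $n\ge1$, and let $F=I_n(f)$ satisfy $E[F^2]=1$ and $E[F^4]\le K$. Then*

$$\sup_xP(|F-x|<\varepsilon)\le\delta\tag{1.1}$$

*whenever $\log(1/\varepsilon)\ge C\log(2n)\,\Lambda(K,\delta)$.*

For two classes of polynomials, the order disappears altogether. We call $F$ *decoupled* if $F=\sum a_{i_1\dots i_n}\xi^1_{i_1}\cdots\xi^n_{i_n}$, where the coefficients are real and $\xi^1,\dots,\xi^n$ are independent standard Gaussian vectors of $\mathbb R^d$.

THEOREM 1.3. *Let $F$ be either decoupled, or a centered holomorphic polynomial of a standard complex Gaussian vector. Assume that $E|F|^2=1$ and $E|F|^4\le K$. Then, whatever the degree and the dimension, (1.1) holds whenever $\log(1/\varepsilon)\ge C\Lambda(K,\delta)$.*

To state our limit theorem, we split the fourth moment of a normalized $F=I_n(f)$ into dyadic blocks:

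$$E[F^4]=1+\sum_{i\ge0}b_i(F)^2,\qquad b_i(F)^2=\sum_{2^i\le p<2^{i+1}}E[J_p(F^2)^2].$$

By the multiplication formula, each $b_i(F)^2$ is an explicit combination of squared norms of the contractions $f\widetilde\otimes_rf$.

THEOREM 1.4. *Let $F_k=I_{n_k}(f_k)$ have unit variance, the orders $n_k\ge1$ being arbitrary, and assume that $F_k$ converges in distribution to $F_\infty$. Then the following conditions are equivalent:*

(i) *$F_k$ converges to $F_\infty$ in total variation;*

(ii) *$F_\infty$ has a density;*

(iii) *$P(F_\infty=0)=0$.*

*They are satisfied in each of the following cases:*

(a) *$\sup_k\sum_ib_i(F_k)^q<\infty$ for some $0<q<2$;*

(b) *the $F_k$ are decoupled and $\sup_kE[F_k^4]<\infty$.*

REMARK 1.5.

1. For fixed $K$ and $\delta$, Theorem 1.2 allows $\varepsilon$ to be a negative power of $n$, while Theorem 1.1 requires $\varepsilon\le(\delta/Cn)^n$. The Paley–Zygmund inequality bounds $|F|$ from below only with probability of order $1/K$.

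2. Let $Z$ be a standard complex Gaussian variable and $F=Z^n/\sqrt{n!}$. One can take $K=2\cdot4^n$, both for $F$ and for the real multiple integral $\sqrt2\operatorname{Re}F$. Since $P(|Z|^2<2\delta)>\delta$, relation (1.1) forces $\varepsilon\le\sqrt2(2\delta)^{n/2}/\sqrt{n!}$ in both cases. For large $n$ and $\delta\ge1/K$, this gives $\log(1/\varepsilon)\ge\Lambda(K,\delta)/C$. Hence the function $\Lambda$ is optimal in that range.

3. We do not know whether the factor $\log(2n)$ in Theorem 1.2 is necessary. Nor do we know whether one can take $q=2$ in (a), which would amount to a bound on the fourth moments. Some assumption is needed, since a product of $k$ independent standard Gaussian variables tends to zero in probability.

4. For bounded orders, (a) is automatic and one recovers the theorem of [13]. The implication (iii) → (i) uses no fourth moment. It applies, for instance, to the Gamma limits of [12].

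5. Small ball bounds that do not involve a degree are known for convex functions (Paouris and Valettas [17]) and for bounded analytic functions on a ball (Nazarov, Sodin and Volberg [11]). For *homogeneous holomorphic* polynomials, a theorem of Berndtsson [3] shows that $P(|F|<e^t)$ is log-concave in $t$. Together with the Paley–Zygmund inequality, this gives a version of Theorem 1.3 with a power of $K$ in place of $\log K$. None of these results applies to a general real chaos. Sharper estimates for particular polynomials are discussed in Section 5.

Here is an outline of the proof. Föllmer's drift [8] joins a Gaussian point to a point where $F$ is not small, at an energy cost of order $\log K$. We restrict $F$ to the *complex* line through these two points. If this restriction is of moderate size on a disc, then $F$ cannot often be very small. Real perturbations of this drift were used by Eldan and Lee [7] for a different anticoncentration problem.

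The difficulty is to bound $F$ after an imaginary displacement, since a displacement of length one may multiply a polynomial of degree $n$ by about $e^{\sqrt n}$. We show that the fourth moment prevents this when the displacement is adapted and takes place during one dyadic time interval. We then combine the intervals by means of an analytic disc, as in the cross theorems for separately analytic functions (see Siciak [20]).

Section 2 collects three lemmas. Theorem 1.2 is proved in Section 3, and Theorems 1.3 and 1.4 in Section 4. Section 5 contains an application.

**2. Preliminaries.** We refer to [14] for Wiener chaos and Malliavin calculus, and to [18] for stochastic calculus. Given an orthonormal basis $(e_i)$ of $\mathfrak H$, the conditional expectations of $I_n(f)$ with respect to $X(e_1),\dots,X(e_d)$ belong to the $n$th chaos and converge in $L^4$. Also, $\Lambda(16K,\delta)\le C\Lambda(K,\delta)$. In proving small ball estimates we may therefore assume that $\mathfrak H=\mathbb R^d$. We then identify $F$ with a polynomial, which we extend to $\mathbb C^d$.

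Let $N,N',N''$ be independent standard Gaussian vectors of $\mathbb R^d$, and put $W_\tau=\sqrt{\tau/2}\,(N'+iN'')$. Formula (2.1) below is the Segal–Bargmann isometry [2].

LEMMA 2.1. *Let $H$ be a polynomial with complex coefficients, $\tau>0$, $y\in\mathbb R^d$, and set $\widetilde H(z)=E[H(z+\sqrt\tau N)]$. Then*

$$E|H(\sqrt\tau N)|^2=E|\widetilde H(W_\tau)|^2,\tag{2.1}$$

$$E|H(N+W_\tau)|^2=\sum_p(1+\tau)^pE|(J_pH)(N)|^2,\tag{2.2}$$

$$E|H(iy+W_\tau)|^2\le e^{|y|^2/\tau}\big(E|H(W_\tau)|^4\big)^{1/2}.\tag{2.3}$$

PROOF. For $a,b\in\mathbb R^d$, we have $E\exp(a\cdot W_\tau+b\cdot\overline W_\tau)=e^{\tau a\cdot b}$. On the generating functions $\exp(a\cdot z-\tau|a|^2/2)$, both sides of the polarized form of (2.1) therefore equal $e^{\tau a\cdot b}$. On the functions $\exp(a\cdot z-|a|^2/2)$, both sides of the polarized form of (2.2) equal $e^{(1+\tau)a\cdot b}$. Expanding in $a$ and $b$ proves the two identities. The density of $iy+W_\tau$ relative to $W_\tau$ has second moment $e^{2|y|^2/\tau}$, so (2.3) follows by Cauchy–Schwarz. □

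From now on, $B$ denotes an $\mathbb R^d$-valued Brownian motion on $[0,1]$, relative to an arbitrary filtration $(\mathscr F_t)$. A *drift* is a progressively measurable $\mathbb C^d$-valued process $w$ such that $\|w\|^2:=\int_0^1|w_t|^2dt<\infty$ a.s. For a real drift $u$, put

$$\mathcal E(u)=\exp\Big(\int_0^1u\cdot dB-\tfrac12\|u\|^2\Big),$$

so that $E[\mathcal E(u)]\le1$. A *polynomial functional* $G$ is a polynomial in the values of a path at finitely many times. We write

$$G[w]=G\Big(B+\int_0^\cdot w_t\,dt\Big).$$

All statements and assumptions about drifts are understood to hold on every filtered probability space.

LEMMA 2.2. *Let $\Delta\subset[0,1]$ be a Borel set and $c\ge1$. Assume that $E[|G[iv]|e^{-c\|v\|^2}]\le M$ for every real drift $v$ vanishing outside $\Delta$. Then*

$$E\big[|G[w]|^{1/2}e^{-c\|w\|^2/2}\big]\le M^{1/2}$$

*for every drift $w$ whose imaginary part vanishes outside $\Delta$.*

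PROOF. Write $w=u+iv$. By stopping and Fatou's lemma, we may assume that $\|u\|$ is bounded. By Girsanov's theorem, $B+\int_0^\cdot u_t\,dt$ is a Brownian motion under $\mathcal E(-u)\,dP$. Hence $E[\mathcal E(-u)|G[w]|e^{-c\|v\|^2}]\le M$. Since $\mathcal E(-u)\mathcal E(u)=e^{-\|u\|^2}$, the Cauchy–Schwarz inequality gives the result. □

The last lemma is a classical inequality of Remez type.

LEMMA 2.3. *Let $g$ be a polynomial in one variable, and assume that $A=\{\lambda\in[0,1]:|g(\lambda)|\le\varepsilon\}$ has measure at least $\beta>0$. Then, for every integer $k\ge1$,*

$$|g(1)|\le(2e/\beta)^k\varepsilon+2^{1-k}\max_{|z|=3}|g(z)|.$$

PROOF. For $1\le j\le k$, let $x_j$ be the first point such that $A\cap[0,x_j]$ has measure $j\beta/k$. Then $x_j\in A$ and $|x_i-x_j|\ge|i-j|\beta/k$. At the point $1$, the Lagrange interpolant of $g$ with these nodes is bounded by

$$\varepsilon\sum_{j=1}^k\frac{(k/\beta)^{k-1}}{(j-1)!(k-j)!}=\varepsilon\frac{(2k/\beta)^{k-1}}{(k-1)!}\le(2e/\beta)^k\varepsilon.$$

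The interpolation error is

$$\frac1{2\pi i}\oint_{|z|=3}\frac{g(z)}{z-1}\prod_{j=1}^k\frac{1-x_j}{z-x_j}\,dz,$$

and its modulus is at most $\frac32\,2^{-k}\max_{|z|=3}|g|$. □

**3. Proof of Theorem 1.2.** Let $F$ be as in the statement. We regard it as the polynomial functional $F(B_1)$. Set $m=\lceil\log_2n\rceil+1$, $t_j=1-2^{-j}$ for $0\le j<m$, and $t_m=1$. The intervals $\Delta_j=(t_{j-1},t_j]$ satisfy

$$|\Delta_j|=1-t_j\quad(1\le j<m),\qquad|\Delta_m|\le1/n.\tag{3.10}$$

3.1. *Imaginary drifts on one interval.* The next lemma uses both that $F$ lies in a single chaos and that $F^2$ has degree $2n$. Complex Gaussian perturbations, and $L^2$ estimates applied to powers of a polynomial, also appear in recent proofs of Bernstein–Markov inequalities; see [5] and the work of Kosov discussed there.

LEMMA 3.1. *If the real drift $v$ vanishes outside one interval $\Delta_j$, then*

$$E\big[|F[iv]|^2e^{-\|v\|^2}\big]\le e\sqrt K.$$

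PROOF. The vector $Y=\int_0^1v_s\,ds$ is $\mathscr F_{t_j}$-measurable, and $|Y|^2\le|\Delta_j|\,\|v\|^2$. Take $W_\tau$ independent of $\mathscr F_1$, and denote by $E_W$ the integration with respect to it.

Suppose first that $j<m$, and write $t=t_j$. By Mehler's formula,

$$F_t(z):=E[F(z+\sqrt{1-t}\,N)]=t^{n/2}F(z/\sqrt t).$$

By (2.1), (2.3) and (3.10),

$$\begin{aligned}E\big[|F(B_1+iY)|^2\,\big|\,\mathscr F_t\big]&=E_W|F_t(B_t+iY+W_{1-t})|^2\\&\le e^{\|v\|^2}\big(E_W|F_t(B_t+W_{1-t})|^4\big)^{1/2}.\end{aligned}$$

The vector $(B_t+W_{1-t})/\sqrt t$ has the law of $N+W_\tau$, with $1+\tau=1/t$. Applying (2.2) to $H=F^2$, we obtain

$$E|F_t(B_t+W_{1-t})|^4=\sum_{p=0}^{2n}t^{2n-p}E[J_p(F^2)^2]\le K.$$

Since $\|v\|$ is $\mathscr F_t$-measurable, the claim follows from Jensen's inequality.

If $j=m$, we use instead the mean value property $F(z)=E_WF(z+W_{1/n})$. With (2.3) and (3.10), it gives

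$$|F(B_1+iY)|^2\le e^{\|v\|^2}\big(E_W|F(B_1+W_{1/n})|^4\big)^{1/2}.$$

By (2.2), $E|F(B_1+W_{1/n})|^4\le(1+1/n)^{2n}K\le e^2K$, and we conclude as before. □

In particular, $E[|F[iv]|e^{-\|v\|^2}]\le K$. Lemma 2.2 then shows that

$$E\big[|F[w]|^{1/2}e^{-\|w\|^2/2}\big]\le K\tag{3.11}$$

whenever the imaginary part of $w$ vanishes outside one interval $\Delta_j$.

3.2. *Complex drifts on several intervals.* Given $T\subset[0,1]$, a real drift $u$ and $z\in\mathbb C$, put

$$u^z=u\mathbf 1_{T^c}+zu\mathbf 1_T.$$

PROPOSITION 3.2. *Let $T$ be the union of $\ell\ge1$ of the intervals $\Delta_j$. For every real drift $u$ and every $z\in\mathbb C$,*

$$E\Big[|F[u^z]|^{1/2}\exp\big\{-(\tfrac12+\ell|z|^2)\|u\|^2\big\}\Big]\le K.$$

PROOF. Let $\sigma$ be the uniform probability on the unit circle. Divide the circle into $\ell$ equal arcs $A_j$, one for each $\Delta_j\subset T$. Let $h_j$ be the function of the Hardy space $H^2$ such that $h_j(0)=i$ and $\operatorname{Im}h_j=\ell\mathbf 1_{A_j}$ a.e. on the circle. Conjugation is a contraction of $L^2(\sigma)$, so $\int|h_j|^2d\sigma\le2\ell$. By M. Riesz's theorem, $h_j\in H^p$ for every finite $p$ (see [6]).

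Put $\varphi_j=\operatorname{Re}z+(\operatorname{Im}z)h_j$. Then $\varphi_j(0)=z$. Since $\operatorname{Re}h_j$ has mean zero, we also have $\int|\varphi_j|^2d\sigma\le2\ell|z|^2$.

Define the drift $w(\zeta)$ to be $u$ outside $T$, and $\varphi_j(\zeta)u$ on each $\Delta_j\subset T$. Then

$$w(0)=u^z,\qquad\int\|w(\zeta)\|^2d\sigma(\zeta)\le(1+2\ell|z|^2)\|u\|^2.$$

For each sample point, $\zeta\mapsto F[w(\zeta)]$ is a polynomial in the $\varphi_j$, and so belongs to $H^1$. Therefore

$$\log|F[u^z]|\le\int\log|F[w(\zeta)]|\,d\sigma(\zeta).$$

By convexity of the exponential,

$$|F[u^z]|^{1/2}e^{-(1/2+\ell|z|^2)\|u\|^2}\le\int|F[w(\zeta)]|^{1/2}e^{-\|w(\zeta)\|^2/2}\,d\sigma(\zeta).$$

For almost every $\zeta\in A_j$, the imaginary part of $w(\zeta)$ vanishes outside $\Delta_j$. It remains to take expectations and to apply (3.11). □

3.3. *From growth estimates to small ball estimates.* The following criterion will be used for all three theorems.

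PROPOSITION 3.3. *Fix $M\ge3$, $c\ge1$, $0<\delta\le1/2$ and a Borel set $T\subset[0,1]$, and put $a=\delta^2/100$. Let $G$ be a polynomial functional such that $E|G(B)|^2=1$ and $E|G(B)|^4\le M$. Write $|G(B)|^2=1+\int_0^1\theta\cdot dB$. Assume that*

$$E\big[|G[u^z]|^{1/2}e^{-c\|u\|^2}\big]\le M\quad\text{for every real drift }u\text{ and }|z|=4,\tag{3.12}$$

$$E\int_{T^c}|\theta_t|^2dt\le\frac{a^4}{2M}.\tag{3.13}$$

*Then $P(|G(B)|\le\varepsilon)\le\delta$ whenever $\log(1/\varepsilon)\ge Cc\,\Lambda(M,\delta)$.*

PROOF. Let $B^0$ be a Brownian motion under $P$, with its augmented natural filtration, and let

$$V_t=E\big[|G(B^0)|^2\,\big|\,\mathscr F_t\big]=1+\int_0^t\theta\cdot dB^0.$$

Since $V_1>0$ a.s., we have $\inf_tV_t>0$ a.s., and $u=\theta/V$ is a real drift. This is Föllmer's drift. Under $dQ=V_1\,dP$, the process $B=B^0-\int_0^\cdot u_t\,dt$ is a Brownian motion, and

$$\log V_1=\int_0^1u\cdot dB+\tfrac12\|u\|^2.\tag{3.14}$$

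We work with $B$ under $Q$, and consider the random polynomial $g(z)=G[u^z]$. Note that $|g(1)|^2=V_1$.

Put $R=16\log(M/a)$. We claim that each of the four events

$$\Big\{\inf_tV_t\le a\Big\},\qquad\{\|u\|^2>R\},\qquad\Big\{\int_{T^c}|\theta_t|^2dt>\frac{a^2}2\Big\},$$

$$\Big\{\max_{|z|=3}|g(z)|^{1/2}>\frac{7M}a\,e^{c\|u\|^2}\Big\}$$

has $Q$-probability at most $a$.

For the first event, apply optional stopping at the time when $V$ reaches $a$. For the second, (3.14) gives $e^{\|u\|^2/16}=\mathcal E(-u/2)^{1/2}V_1^{1/4}$. Since $E_Q[V_1]\le M$, Hölder's inequality yields $E_Q[e^{\|u\|^2/16}]\le M^{1/4}$, and Markov's inequality applies. For the third, use $Q(A)\le(MP(A))^{1/2}$ and (3.13). For the fourth, $|g|^{1/2}$ is subharmonic, so its maximum on $|z|=3$ is at most seven times its mean on $|z|=4$. The bound then follows from (3.12).

Let $\Omega'$ be the complement of the union of these events, and put $\lambda_0=(2R)^{-1/2}$. Then $Q(\Omega')\ge1-4a$, and on $\Omega'$,

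$$|g(1)|>\sqrt a,\qquad\max_{|z|=3}|g(z)|\le M':=(7M/a)^2e^{2cR},$$

$$\|u^\lambda\|^2\le\tfrac12+\lambda^2R\le1\quad\text{for }0\le\lambda\le\lambda_0.$$

Now suppose that $P(|G(B^0)|\le\varepsilon)>\delta$. Fix $\lambda\in[0,\lambda_0]$, and let $w$ be the drift $u^\lambda$, set to zero after $\int_0^t|u^\lambda_s|^2ds$ reaches $1$. By Girsanov's theorem and Cauchy–Schwarz,

$$\delta<E_Q\big[\mathcal E(-w)\mathbf 1_{\{|G[w]|\le\varepsilon\}}\big]\le\big(e\,Q(|G[w]|\le\varepsilon)\big)^{1/2}.$$

On $\Omega'$ we have $G[w]=g(\lambda)$. Hence

$$Q\big(\Omega'\cap\{|g(\lambda)|\le\varepsilon\}\big)\ge\delta^2/e-4a>\delta^2/4.$$

By Fubini's theorem, there is a point of $\Omega'$ at which $|g|\le\varepsilon$ on a subset of $[0,1]$ of measure at least $\beta=\lambda_0\delta^2/4$. Apply Lemma 2.3 at this point, with $k=\lceil\log_2(4M'/\sqrt a)\rceil$. We get $\sqrt a/2<(2e/\beta)^k\varepsilon$. Finally,

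$$k\le Cc\log(M/\delta),\qquad\log(2e/\beta)\le C\log(\delta^{-1}\log M),$$

so that $\log(1/\varepsilon)<Cc\,\Lambda(M,\delta)$. □

3.4. *End of the proof.* Fix $x$, and set

$$G=(F-x)/\sqrt{1+|x|^2}.\tag{3.15}$$

Then $E|G|^2=1$ and $|G|\le1+|F|$, so that $E|G|^4\le16K$. Take $T=(0,1]$, for which (3.13) is trivial. By Proposition 3.2, condition (3.12) holds with $M=16K$ and $c=17m$. Since $|G|\le|F-x|$ and $m\le C\log(2n)$, Proposition 3.3 proves Theorem 1.2.

**4. Proofs of Theorems 1.3 and 1.4.** For Theorem 1.3, it suffices to show that

$$E\big[|F[zu]|^{1/2}e^{-C|z|^2\|u\|^2}\big]\le1\tag{4.1}$$

for every real drift $u$ and every $z\in\mathbb C$, once $F$ is suitably realized as a polynomial functional. Indeed, Proposition 3.3 then applies to (3.15), with $T=[0,1]$, $M=16K$ and a universal $c$.

4.1. *Holomorphic polynomials.* Let $B=(B',B'')$ take values in $\mathbb R^{2d}$, and evaluate $F$ at $(B_1'+iB_1'')/\sqrt2$. Given $u=(u',u'')$, define a real drift $\tilde u$ by $\tilde u'+i\tilde u''=z(u'+iu'')$. Then $F[zu]=F[\tilde u]$ and $\|\tilde u\|=|z|\,\|u\|$. Lemma 2.2, with $\Delta=\varnothing$ and $M=1$, gives (4.1).

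4.2. *Decoupled chaoses.* The next inequality will be iterated $n$ times, so its right-hand side has to be exactly one.

LEMMA 4.1. *If $A$ is a linear map from $\mathbb C^d$ to a complex Hilbert space, with Hilbert–Schmidt norm one, then*

$$E\Big[\sup_{y\in\mathbb R^d}|A(N+iy)|\,e^{-C|y|^2}\Big]\le1.$$

PROOF. Write $A^*A=S+iU$, with $S$ real symmetric and $U$ real antisymmetric. Then $S\ge0$, $\operatorname{tr}S=1$ and $s:=\|S\|_{HS}\le1$. Both $S+iU$ and $S-iU$ are nonnegative, so their product has a nonnegative trace. This means that $\|U\|_{HS}\le s$. For $\eta>0$,

$$\begin{aligned}|A(N+iy)|^2&=N\cdot SN+2y\cdot UN+y\cdot Sy\\&\le N\cdot SN+\eta|UN|^2+(1+\eta^{-1})|y|^2.\end{aligned}$$

For $r\ge0$, let $\psi(r)=\frac12(1+r)-\frac12(\sqrt r-1)_+^2$. This function is increasing and dominates $\sqrt r$. It also satisfies $\psi(r+h)\le\psi(r)+h/2\le e^h\psi(r)$ for $h\ge0$. With $C=1+\eta^{-1}$, the expectation in the statement is therefore at most

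$$E[\psi(N\cdot SN)]+\tfrac12\eta s^2=1-\tfrac12E\big[(\sqrt{1+\zeta}-1)_+^2\big]+\tfrac12\eta s^2,$$

where $\zeta=N\cdot SN-1$.

The variable $\zeta$ is centered, with $E[\zeta^2]=2s^2$ and $E[\zeta^4]\le60s^4$. Hölder's inequality gives $E[\zeta_+]\ge s/6$, and Cauchy–Schwarz then gives $P(\zeta\ge s/12)\ge1/288$. On this event, $\sqrt{1+\zeta}-1\ge s/30$. It suffices to take $\eta=1/(288\cdot900)$. □

Realize $\xi^j$ as $\sqrt n(B_{j/n}-B_{(j-1)/n})$. Given a real drift $v$, put $Y^j=\sqrt n\int_{(j-1)/n}^{j/n}v_t\,dt$, so that $\sum_j|Y^j|^2\le\|v\|^2$. Let $A_j$ be the tensor obtained by inserting $\xi^1+iY^1,\dots,\xi^j+iY^j$ in the first $j$ arguments of $F$. Thus $\|A_0\|_{HS}=1$ and $A_n=F[iv]$.

The tensor $A_{j-1}$ is $\mathscr F_{(j-1)/n}$-measurable, and $\xi^j$ is independent of this $\sigma$-field. By Lemma 4.1,

$$\|A_j\|_{HS}\exp\Big(-C\sum_{r\le j}|Y^r|^2\Big),\qquad0\le j\le n,$$

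is a supermartingale. Hence $E[|F[iv]|e^{-C\|v\|^2}]\le1$. Lemma 2.2, with $\Delta=[0,1]$, gives (4.1), and Theorem 1.3 is proved.

4.3. *Equivalence of (i)–(iii).* Each $F_k$ has a density (Shigekawa [19]), so (i) → (ii) → (iii). For (iii) → (i), we follow the integration by parts method of [13], keeping all constants independent of the order.

For $F=I_n(f)$ of unit variance, put $\Gamma=\|DF\|^2/n$ and $S=\|D^2F\|/n$, where $D$ is the Malliavin derivative. Then $E[S^2]\le1$ and $|\langle DF,D\Gamma\rangle|\le2nS\Gamma$. Apply the identity $nE[FH]=E\langle DF,DH\rangle$ to $H=\phi(F)\chi(\Gamma)$, where $\phi$ and $\chi$ are smooth with bounded derivatives. This yields

$$\big|E[\phi'(F)\Gamma\chi(\Gamma)]-E[F\phi(F)\chi(\Gamma)]\big|\le2E\big[|\phi(F)|\,S\,\Gamma|\chi'(\Gamma)|\big].\tag{4.2}$$

First take $\phi(x)=x$. For $0<\eta<1$, choose $0\le\chi\le1$ equal to $1$ on $[0,\eta^2]$ and to $0$ on $[\eta,\infty)$, with $|y\chi'(y)|\le2/\log(1/\eta)$. Then (4.2) implies

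$$P(\Gamma\le\eta^2)\le P(|F|\le\varepsilon)+\varepsilon^{-2}\Big(\eta+\frac4{\log(1/\eta)}\Big).$$

Under (iii), the variables $\Gamma_k$ associated with $F_k$ therefore satisfy

$$\lim_{\eta\to0}\limsup_{k\to\infty}E\Big[\frac\eta{\Gamma_k+\eta}\Big]=0.\tag{4.3}$$

Next take $\chi(y)=1/(y+\eta)$. By (4.2), the measure $\nu(A)=E[\mathbf 1_A(F)\Gamma/(\Gamma+\eta)]$ satisfies $|\int\phi'\,d\nu|\le2\|\phi\|_\infty/\eta$. It thus has a density whose variation is at most $2/\eta$. Denote by $\mu_k$ the law of $F_k$, and by $\gamma_s$ the law $\mathscr N(0,s^2)$. In the variation norm, we obtain

$$\|\mu_k-\mu_k*\gamma_s\|\le2E\Big[\frac\eta{\Gamma_k+\eta}\Big]+\frac{2s}\eta.$$

For each $s>0$, the sequence $\mu_k*\gamma_s$ converges in this norm. By (4.3), $(\mu_k)$ is then a Cauchy sequence, which proves (i).

4.4. *Cases (a) and (b).* In case (b), condition (iii) follows from Theorem 1.3.

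For (a), let $F=I_n(f)$ have unit variance and satisfy $\sum_ib_i(F)^q\le b$. Its fourth moment is at most $K=3+b^{2/q}$. It suffices to find, for each $\delta$, an $\varepsilon>0$ depending only on $(b,q,\delta)$ such that $P(|F|<\varepsilon)\le\delta$. As before, we may work in finite dimension.

Apply the notation of Proposition 3.3 to $G=F$. We have

$$\epsilon_j:=E\int_{\Delta_j}|\theta_t|^2dt=\sum_{p=1}^{2n}(t_j^p-t_{j-1}^p)\,E[J_p(F^2)^2].$$

Let $2^i\le p<2^{i+1}$ with $p\le2n$, so that $i\le m$. Then $t_j^p-t_{j-1}^p\le p|\Delta_j|\le4\cdot2^{i-j}$. If $j<i$, we also have $t_j^p\le\exp(-2^{i-j})\le2^{j-i}$. Consequently,

$$\epsilon_j\le4\sum_i2^{-|i-j|}b_i(F)^2,\qquad\sum_j\epsilon_j^{q/2}\le C_qb,$$

where $C_q$ depends only on $q$.

Let $T$ be the union of $\Delta_1$ and of the intervals $\Delta_j$ for which $\epsilon_j>\eta$. It consists of $\ell\le1+C_qb\,\eta^{-q/2}$ intervals, and

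$$E\int_{T^c}|\theta_t|^2dt\le C_qb\,\eta^{1-q/2}.$$

Since $q<2$, we can choose $\eta=\eta(b,q,\delta)$ so that (3.13) holds with $M=K$. Proposition 3.2 gives (3.12) with $c=17\ell$, and Proposition 3.3 provides the required $\varepsilon$. Theorem 1.4 is proved.

**5. Further remarks.** Koehler and Leung [10] recently proved the anticoncentration conjecture for Gaussian permanents, and analogous estimates for hafnians are due to Pant [16] and Zhao [21]. For those particular polynomials, their bounds are sharper than ours. Our theorems need only a moment computation, so they remain valid when the terms are given arbitrary signs.

COROLLARY 5.1. *Let $n\ge3$, and let the $N_{ij}$ be independent standard Gaussian variables. For arbitrary deterministic signs, set*

$$F=\frac1{\sqrt{n!}}\sum_{\pi\in\mathfrak S_n}\pm\prod_{i=1}^nN_{i\pi(i)},\qquad H=\frac1{\sqrt{(2n-1)!!}}\sum_\pi\pm\prod_{\{i<j\}\in\pi}N_{ij},$$

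*where the second sum runs over the perfect matchings of $\{1,\dots,2n\}$. For $1/n\le\delta\le1/2$, each of the inequalities*

$$|F|\ge n^{-C\log(\delta^{-1}\log n)},\qquad|H|\ge n^{-C\log n\,\log(\delta^{-1}\log n)}$$

*holds with probability at least $1-\delta$.*

PROOF. Both variables belong to the $n$th chaos and have unit variance, and $F$ is decoupled. Monomials in the $N_{ij}$ have nonnegative expectations, so the fourth moments are largest when all signs are positive.

View a permutation as a matching between rows and columns. In Wick's formula for four matchings, each vertex receives one of the three pairings of $\{1,2,3,4\}$, and matched vertices receive the same pairing. A term thus corresponds to a partition of the vertices into three classes, together with two perfect matchings of each class. Hence

$$E[F^4]\le\frac1{n!^2}\sum_{a+b+c=n}\binom n{a,b,c}^2(a!\,b!\,c!)^2=\binom{n+2}2.$$

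Similarly, with $\rho_a=(2a-1)!!^2/(2a)!$,

$$E[H^4]\le\rho_n^{-1}\sum_{a+b+c=n}\rho_a\rho_b\rho_c=2n+1,$$

because $\sum_a\rho_ax^a=(1-x)^{-1/2}$. It remains to apply Theorem 1.3 to $F$ and Theorem 1.2 to $H$. □
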